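# A residue proof that the center of a cyclotomic KLR algebra is the cohomology of a quiver variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** Webster constructed a map from the cohomology of a Nakajima quiver variety to the center of a cyclotomic KLR algebra. He proved that it is injective in simply-laced type and bijective in type ADE. We give a short proof by induction on the number of strands, using an explicit residue trace and the projective bundle formula in place of current algebras. The same argument gives bijectivity for every quiver without loops, over every field.

## 1. The theorem

Let $\Gamma$ be a finite quiver without loops, with vertex set $I$ and $d_{ij}$ arrows $i\to j$. Fix $w\in\mathbb N^I$ and a field $\Bbbk$. For $v=\sum v_i\alpha_i\in\mathbb N^I$, let $M_v=\mathfrak M^\lambda_\mu$ be the complex Nakajima quiver variety and $A_v=R^\lambda_\mu$ the cyclotomic KLR algebra over $\Bbbk$. Here $\lambda=\sum w_i\Lambda_i$ and $\mu=\lambda-v$.

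Let $S_v$ be the ring of polynomials over $\Bbbk$ in $v_i$ variables of each colour $i$ that are symmetric in each colour. There are algebra maps
$$H^*(M_v;\Bbbk)\xleftarrow{\ \kappa_g\ }S_v\xrightarrow{\ \kappa_a\ }Z(A_v).$$
The first substitutes the Chern roots of the tautological bundles $V_i$, and is onto by [MN]. The second substitutes the dots.

**Theorem.** *The map $\kappa_a$ is onto, and $\ker\kappa_a=\ker\kappa_g$. Hence there is a unique algebra isomorphism*
$$\phi\colon H^*(M_v;\Bbbk)\xrightarrow{\ \sim\ } Z(A_v)\qquad\text{with}\qquad\phi\kappa_g=\kappa_a .$$
*For $\Bbbk=\mathbb C$, it is the map $\phi$ of [W].*

### Previous results

Over $\mathbb C$, Webster [W, Theorem A] proved that $\phi$ is injective in simply-laced type and bijective in type ADE. The finite type isomorphism is also due to Shan–Varagnolo–Vasserot [SVV], and to Brundan [B] in type A.

Webster's proof matches two current algebra actions, which requires comparing dualities on the 2-Kac–Moody algebra. Injectivity then follows from Nakajima's cyclicity theorem. Surjectivity uses the identification of the center with a dual Weyl module [BHLW, SVV] and the structure of that module [KN].

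The strongest result I know is that of Hu–Mathas–Shi–Webster [HMSW]. They simplify the construction using Kirwan surjectivity, and prove $\ker\kappa_a=\ker\kappa_g$ over any field. Their proof uses the characteristic zero map of [W], an integral loop algebra acting on both sides, and an integral cyclicity theorem. They also prove surjectivity for the $e$-cycle when the characteristic is $0$, equal to $e$, or prime to $e$, using dimension formulas for centers of Hecke algebras.

### What is new

The proof below uses no Lie algebra action, Weyl module, cyclicity theorem, 2-category or dimension count. It uses no lemma of [W] or [HMSW]. Quantized quiver varieties appear only in §7, to recall the definition of Webster's map. The argument does not depend on the type of $\Gamma$, so it also proves that $\kappa_a$ is onto for all these algebras. To my knowledge this statement, the center conjecture, is new in this generality.

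The idea is as follows. Two kinds of vanishing obey the same recursion when a strand is removed: vanishing against a residue trace on $A_v$, and vanishing against all cycles in the core of $M_v$. This identifies the kernels. For surjectivity, a trace $\tau$ on $A_v$ gives a class on each Hecke correspondence, and the identity $\tau(ab)=\tau(ba)$ makes these classes descend to the core.

## 2. Notation and quoted results

Put $n=|v|$. For a Laurent series $G$ in $x^{-1}$, let $\operatorname{Res}_xG$ be the coefficient of $x^{-1}$ and $[G]_+$ the polynomial part. Rational functions are expanded at $x=\infty$. Thus
$$\operatorname{Res}_x\frac{G(x)}{x-y}=[G]_+(y).\tag{1}$$

If $v=u+\alpha_i$, calling one variable of colour $i$ by the name $x$ gives a map $S_v[x]\to S_u[x]$. It is onto: to obtain the elementary symmetric functions of the other variables of colour $i$, divide $\prod(z-x_a)$ by $z-x$. Everything we attach to an element of $S_v[x]$ depends only on its image, so we pass freely between the two rings.

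### The algebras

Let $\nu$ run over the words of content $v$. The group $\mathfrak S_n$ acts on $\mathbb F_v=\bigoplus_\nu\Bbbk(x_1,\dots,x_n)e(\nu)$ by permuting variables and letters. Write elements of $K_v=\mathbb F_v\rtimes\mathfrak S_n$ as $a=\sum_\pi a_\pi\pi$ with $a_\pi\in\mathbb F_v$.

By the basis theorem [KL, Theorem 2.5; R, §3.2], the KLR algebra $R_v$ is the subalgebra of $K_v$ generated by $\mathrm{Pol}=\bigoplus_\nu\Bbbk[x_1,\dots,x_n]e(\nu)$ and the elements $\psi_r$ given by
$$\psi_re(\nu)=\begin{cases}(x_{r+1}-x_r)^{-1}(1-s_r)\,e(\nu)&\text{if }\nu_r=\nu_{r+1},\\ s_r\,(x_{r+1}-x_r)^{d_{\nu_r\nu_{r+1}}}\,e(\nu)&\text{otherwise.}\end{cases}$$
It has a left $\mathrm{Pol}$-basis $\{\psi_\pi\}$, obtained by choosing a reduced word for each $\pi$. Each $\psi_\pi$ is a unit of $\mathbb F_v$ times $\pi$, plus terms involving shorter permutations.

The parameters are $Q_{ij}(x,y)=(x-y)^{d_{ji}}(y-x)^{d_{ij}}$, as in [W]. The algebra $A_v$ is the quotient of $R_v$ by the ideal generated by the elements $x_1^{w_{\nu_1}}e(\nu)$. The ring $S_v=\mathrm{Pol}^{\mathfrak S_n}$ is central in $K_v$.

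In any of these algebras, $e_i$ and $e_{ii}$ denote the sums of the $e(\nu)$ with $\nu$ ending in $i$ and in $ii$ respectively. Let $v=u+\alpha_i$ and put $\psi=\psi_{n-1}e_{ii}$, which is $0$ if $u_i=0$. Adding a last strand maps $R_u$ to $e_iR_ve_i$, and likewise for $K$ and $A$. The basis theorem gives
$$e_iR_ve_i=R_u\psi R_u+\sum_{k\ge0}x_n^kR_u\tag{2}$$
(see [Ka, Theorem 2.2]). Put $m=w_i-2u_i+\sum_j(d_{ij}+d_{ji})u_j$. We quote two standard facts about the cyclotomic quotients.

**(A1)** (Kang–Kashiwara [KK]; see [Ka, Theorem 3.4].) If $m\geq0$, then $e_iA_ve_i=A_u\psi A_u+\sum_{0\le k<m}x_n^kA_u$. If $m<0$, every element of $e_iA_ve_i$ can be written as $\sum_p b_p\psi b_p'$ with $b_p,b_p'\in A_u$ satisfying $\sum_p b_px_{n-1}^ke_ib'_p=0$ in $A_u$ for $0\le k<-m$.

**(A2)** ([SVV, Proposition 3.10].) The algebra $A_v$ admits a nondegenerate trace.

Here a *trace* is a linear form $\tau$ with $\tau(ab)=\tau(ba)$.

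### The varieties

The core $L_v\subset M_v$ is projective. It parametrizes stable nilpotent modules $V$ of dimension $v$ over the preprojective algebra, with framing maps $V_i\to W_i=\mathbb C^{w_i}$ [N1, Lemma 5.9]. The preprojective relations say that the maps out of and into each $V_i$, taken with the usual signs, form a complex
$$V_i\xrightarrow{\ \sigma_i\ }W_i\oplus\bigoplus_jV_j^{\oplus(d_{ij}+d_{ji})}\longrightarrow V_i .$$
The second map is zero on $W_i$. Stability says that every $\sigma_i$ is injective. We obtain a map of vector bundles on $L_v$,
$$\beta_i\colon\operatorname{coker}\sigma_i\to V_i.$$

We quote two facts, both also used in [HMSW].

**(G1)** (Nakajima [N2], in particular Theorem 7.3.5.) The inclusion $L_v\subset M_v$ is a homotopy equivalence, and the cycle map $\mathrm{CH}_*(L_v)\to H_*(L_v;\mathbb Z)$ is an isomorphism of free abelian groups. Thus integration identifies $H^*(M_v;\Bbbk)$ with $\operatorname{Hom}(\mathrm{CH}_*(L_v),\Bbbk)$.

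**(G2)** (McGerty–Nevins [MN, Theorem 1.1].) The map $\kappa_g$ is onto over $\mathbb Z$, and hence over $\Bbbk$.

Fact (G2) postdates [W], which obtains its ADE case as a corollary. Here it is an input. It concerns $M_v$ alone, and gives no information about $\ker\kappa_g$ or about $A_v$.

## 3. The residue trace

Put $q_{ij}=Q_{ij}$ for $i\ne j$, and $q_{ii}(x,y)=(x-y)^{-2}$. Since $q_{ij}(x,y)=q_{ji}(y,x)$, the element
$$\Omega=\sum_\nu e(\nu)\prod_ax_a^{-w_{\nu_a}}\prod_{a<b}q_{\nu_a\nu_b}(x_a,x_b)^{-1}$$
is $\mathfrak S_n$-invariant. For $h=\sum h_\nu e(\nu)\in\mathbb F_v$, let $\operatorname{Res}h=\sum_\nu\operatorname{Res}_{x_1}\cdots\operatorname{Res}_{x_n}h_\nu$. Define
$$t(a)=\operatorname{Res}(a_1\Omega)\qquad(a\in K_v),$$
where $a_1$ is the coefficient of the identity permutation.

For $a\in R_v$, all denominators are products of variables and differences of variables. For such functions, $\operatorname{Res}$ takes the coefficient of $(x_1\cdots x_n)^{-1}$ after each $(x_c-x_b)^{-1}$ with $b<c$ is expanded as $\sum_{l\ge0}x_b^lx_c^{-l-1}$. Similar residues define pairings on shuffle algebras; see [Ne].

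**Lemma 1.** *The form $t$ is a trace on $R_v$, and it factors through $A_v$.*

*Proof.* Clearly $t(ap)=t(pa)$ for $p\in\mathrm{Pol}$. Fix $r$, put $s=s_r$, and write $\psi_r=c+ds$ with $c,d\in\mathbb F_v$. Then
$$t(a\psi_r-\psi_ra)=\operatorname{Res}\big(h-s(h)\big),\qquad h=a_s\,s(d)\,\Omega .$$
The transposition $s$ preserves the order of every pair of indices other than $\{r,r+1\}$. So the right side vanishes if $h$ has no pole along $x_r=x_{r+1}$. We check this.

Given $\pi\notin\{1,s\}$, choose $b\notin\{r,r+1\}$ with $\pi(b)\ne b$. The operation $a\mapsto ax_b-x_{\pi(b)}a$ preserves $R_v$ and multiplies each coefficient $a_\rho$ by $x_{\rho(b)}-x_{\pi(b)}$. It therefore kills $a_\pi$, and multiplies $a_1$ and $a_s$ by $x_b-x_{\pi(b)}$. Doing this for every such $\pi$ gives $D(a_1+a_ss)\in R_v$, where $D$ is a polynomial prime to $x_r-x_{r+1}$.

By the triangularity of the basis, this element lies in $\mathrm{Pol}+\mathrm{Pol}\,\psi_r$. Thus $Da_s\in\mathrm{Pol}\cdot d$, and $Dh\in\mathrm{Pol}\cdot d\,s(d)\,\Omega$. Finally,
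$$d\,s(d)\,e(\nu)=\pm q_{\nu_r\nu_{r+1}}(x_r,x_{r+1})\,e(\nu)$$
cancels the corresponding factor of $\Omega$. So $h$ has no pole along $x_r=x_{r+1}$, and $t$ is a trace.

For $a\in R_v$, the expansion of $x_1^{w_{\nu_1}}e(\nu)a_1\Omega$ contains no negative power of $x_1$. Hence $t(x_1^{w_{\nu_1}}e(\nu)a)=0$, and the trace $t$ kills the cyclotomic ideal. ∎

Write $a\equiv0$ if $t(aR_v)=0$. Such elements form a two-sided ideal of $R_v$.

Like the form in [SVV], $t$ can be computed one strand at a time. For $v=u+\alpha_i$ and any word $\nu$ of content $u$, put
$$\omega_i(x)=x^{-w_i}\prod_{a=1}^{n-1}q_{\nu_ai}(x_a,x)^{-1}\in S_u((x^{-1})).$$
This series has leading term $\pm x^{-m}$. Define
$$\varepsilon\colon e_iK_ve_i\to K_u,\qquad \varepsilon(a)=\sum_{\pi\in\mathfrak S_{n-1}}\operatorname{Res}_{x_n}\!\big(a_\pi\,\omega_i(x_n)\big)\,\pi .$$
This is a map of $K_u$-bimodules, and $t(\varepsilon(a))=t(a)$. By the definition and (1), for $f\in S_u[x]$ we have
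$$\varepsilon\big(f(x_n)e_i\big)=\operatorname{Res}_x(f\omega_i),\qquad
\varepsilon\big(f(x_n)\psi\big)=\varepsilon\big(\psi f(x_n)\big)=[f\omega_i]_+(x_{n-1})\,e_i .\tag{3}$$
These are the familiar bubble and curl formulas of the diagrammatic calculus. By (2) and (3), $\varepsilon$ maps $e_iR_ve_i$ into $R_u$. Also $a\equiv0$ implies $\varepsilon(a)\equiv0$, since $t(\varepsilon(a)b)=t(ab)$ for $b\in R_u$.

## 4. Two lemmas on Chow groups

A *class* on a projective scheme $Y$ is a polynomial over $\Bbbk$ in Chern classes of vector bundles. Write $g\approx0$ on $Y$ if $\int_\gamma g=0$ for all $\gamma\in\mathrm{CH}_*(Y)$. Such classes form an ideal, and the property is preserved by pullback. For a bundle $E$, let $\chi_E(x)$ be the monic polynomial whose roots are the Chern roots of $E$.

Given a map of bundles $\beta\colon E\to F$ on $Y$, put $\omega=\chi_F/\chi_E$ and
$$Y^+=\{\text{lines }\ell\subset E\text{ with }\beta(\ell)=0\},\qquad Y^-=\{\text{hyperplanes }H\subset F\text{ containing }\beta(E)\}.$$
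The variable $x$ stands for $c_1(\ell)$ on $Y^+$ and for $c_1(F/H)$ on $Y^-$. The next lemma is a numerical analogue of Jiang's projectivization formula [J]. It needs no assumption on dimensions.

**Lemma 2.** *Let $g(x)$ be a polynomial whose coefficients are classes on $Y$. Then $g\approx0$ on $Y^+$ if and only if*
$$\operatorname{Res}_x(x^kg\omega)\approx0\text{ on }Y\text{ for all }k\ge0,\qquad\text{and}\qquad[g\omega]_+\approx0\text{ on }Y^- .$$

*Proof.* The scheme $Y^+\subset\mathbb P(E)$ is the zero locus of a section of $\operatorname{Hom}(\ell,F)$, whose top Chern class is $\pm\chi_F(x)$. Pullback to $\mathbb P(E)$, followed by the Gysin map of this section [F, §6.2], gives a map $\Phi_0\colon\mathrm{CH}_*(Y)\to\mathrm{CH}_*(Y^+)$. Pushforward from $\mathbb P(E)$ sends a polynomial $h(x)$ to $\pm\operatorname{Res}_x(h/\chi_E)$. Therefore
$$\int_{\Phi_0\gamma}g=\pm\int_\gamma\operatorname{Res}_x(g\omega).$$

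Apply the same construction to $E\to H$ over $Y^-$, and push forward along $Y^-\times_YY^+\to Y^+$. This gives $\Phi_1\colon\mathrm{CH}_*(Y^-)\to\mathrm{CH}_*(Y^+)$. Since $\chi_H(x)=\chi_F(x)/(x-c_1(F/H))$, formula (1) gives
$$\int_{\Phi_1\gamma}g=\pm\int_\gamma[g\omega]_+ .$$
This proves "only if".

For the converse, the conditions on $g$ imply the same conditions on $xg$, because $[xg\omega]_+=x[g\omega]_++\operatorname{Res}_x(g\omega)$. So it suffices to show that the images of $\Phi_0$ and $\Phi_1$ generate $\mathrm{CH}_*(Y^+)$ over $\mathbb Z[x]$.

This assertion makes sense for quasi-projective $Y$. Both maps commute with pushforward from closed subsets of $Y$ and with restriction to open subsets [F, Theorem 6.2]. By excision [F, Proposition 1.8] and noetherian induction, we may assume that $Y$ is reduced and that $\operatorname{coker}\beta$ has constant rank $c$.

Then $\rho\colon Y^+\to Y$ is the projective bundle of $\ker\beta$, so the cycles $\rho^*\gamma$ generate $\mathrm{CH}_*(Y^+)$ over $\mathbb Z[x]$. If $c=0$, then $\Phi_0\gamma=\rho^*\gamma$. If $c>0$, then $\rho'\colon Y^-\to Y$ is a $\mathbb P^{c-1}$-bundle, and the excess bundle [F, Theorem 6.3] in the definition of $\Phi_1$ is $\operatorname{Hom}(\ell,H/\beta(E))$. On each fibre $\mathbb P^{c-1}$ of $Y^-\times_YY^+\to Y^+$, this is the tautological hyperplane bundle, whose top Chern class has degree $\pm1$. Hence $\Phi_1(\rho'^*\gamma)=\pm\rho^*\gamma$. ∎

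A morphism $p\colon P\to L$ of projective schemes is an *envelope* if every closed subvariety $Z\subset L$ is the birational image of a closed subvariety $\tilde Z\subset P$. In that case $p_*$ is onto. The following descent lemma is standard (see [Ki]); we include its proof.

**Lemma 3.** *Let $p$ be an envelope. If a homomorphism $\theta\colon\mathrm{CH}_*(P)\to\Bbbk$ satisfies $\theta\,\mathrm{pr}_{1*}=\theta\,\mathrm{pr}_{2*}$ on $\mathrm{CH}_*(P\times_LP)$, then it factors through $p_*$.*

*Proof.* Define $\theta'$ on cycles of $L$ by $\theta'[Z]=\theta[\tilde Z]$. Let $T\subset P$ be a subvariety with image $Z$. The closure of the graph of $T\to Z\dashrightarrow\tilde Z$ lies in $P\times_LP$. Its two pushforwards are $[T]$ and $\deg(T/Z)[\tilde Z]$, where the degree is $0$ if $\dim T>\dim Z$. So $\theta=\theta'p_*$ on cycles. The divisor of a rational function on $Z$ is the pushforward of its divisor on $\tilde Z$, so $\theta'$ respects rational equivalence. ∎

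## 5. Comparing the kernels

For $v=u+\alpha_i$, let $P_i(v)$ be the Hecke correspondence of pairs $U\subset V$ with $U\in L_u$ and $V\in L_v$. Put $x=c_1(V_i/U_i)$. If $v_i=0$, let $P_i(v)$ be empty.

We recall Nakajima's two descriptions of this space [N2, §5.4]. Given $V$, the submodule $U$ is specified by a hyperplane of $V_i$ containing the image of $\beta_i$. Given $U$, the module $V$ is specified by the line $\sigma_i(V_i)/\sigma_i(U_i)$, which can be any line killed by the map $\beta_i$ of $U$. Both descriptions hold in families. Thus, with respect to $\beta_i$,
$$P_i(v)=L_v^-=L_u^+,$$
and the three meanings of $x$ agree. On $L_u$, the series of Lemma 2 is
$$\omega=\frac{\chi_{U_i}(x)^2}{x^{w_i}\prod_j\chi_{U_j}(x)^{d_{ij}+d_{ji}}}=\pm\,\omega_i(x).$$

For $v\neq0$, the map $\bigsqcup_iP_i(v)\to L_v$ is an envelope. Indeed, a nonzero nilpotent module has a one-dimensional quotient. So at the generic point of any subvariety, some $\beta_i$ is not onto, and we can choose a hyperplane containing its image over the function field.

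**Proposition 4.**

(a) *For $f\in S_v$, we have $f\approx0$ on $L_v$ if and only if $f\equiv0$ in $R_v$.*

(b) *For $f\in S_v[x]$, we have $f\approx0$ on $P_i(v)$ if and only if $f(x_n)e_i\equiv0$ in $R_v$.*

*Proof.* We use induction on $n$. The case $n=0$ is trivial, as is (b) when $v_i=0$.

For (b), let $v=u+\alpha_i$ and view $f$ in $S_u[x]$. The condition $f(x_n)e_i\equiv0$ says that $t(f(x_n)a)=0$ for all $a\in e_iR_ve_i$. By (2) and (3), this is equivalent to
$$\operatorname{Res}_x(x^kf\omega_i)\equiv0\ \text{ for all }k\geq 0,\qquad\text{and}\qquad[f\omega_i]_+(x_{n-1})e_i\equiv0\qquad\text{in }R_u.$$
By induction, these are exactly the conditions of Lemma 2 for $Y=L_u$, $Y^-=P_i(u)$ and $Y^+=P_i(v)$.

Part (a) follows from (b), because $\sum_i e_i=1$ and $\bigsqcup_i P_i(v)\to L_v$ is an envelope. ∎

Lemma 1, Proposition 4(a) and (G1) already give $\ker\kappa_a\subset\ker\kappa_g$. With (G2) and §7, this is the injectivity half of Webster's theorem.

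## 6. Surjectivity

To apply Lemma 3 we need one direction of Proposition 4 for the fibre product
$$P_{ij}(v)=P_i(v)\times_{L_v}P_j(v).$$
Let $x$ and $y$ be the classes coming from the two factors. Let $S_v[x,y]$ act on $e_iR_ve_j$ by
$$(fx^ky^l)\cdot a=f\,x_n^k\,a\,x_n^l.$$

**Proposition 5.** *Let $F\in S_v[x,y]$. If $F\cdot a\equiv0$ for all $a\in e_iR_ve_j$, then $F\approx0$ on $P_{ij}(v)$.*

*Proof.* We use induction on $n$, and may assume that $P_{ij}(v)$ is nonempty.

**Case $i\ne j$.** Put $u=v-\alpha_i-\alpha_j$. Intersecting the two submodules of $V$ gives an isomorphism
$$P_{ij}(v)\cong P_i(u+\alpha_i)\times_{L_u}P_j(u+\alpha_j)$$
that preserves $x$ and $y$. Its inverse takes the pushout of the two extensions.

Write the image of $F$ in $S_u[x,y]$ as $\sum f_{kl}x^ky^l$. Split the series
$$F\,\omega_i(x)\,\omega_j(y)=G_{++}+G_{+-}+G_{-+}+G_{--},$$
where the signs record whether the exponents of $x$ and $y$ are nonnegative or negative. By Lemma 2, applied once in each variable, it suffices to prove the following:

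1. all coefficients of $G_{--}$ are $\approx0$ on $L_u$;
2. the coefficient of each power of $y$ in $G_{+-}$ is $\approx0$ on $P_i(u)$;
3. the coefficient of each power of $x$ in $G_{-+}$ is $\approx0$ on $P_j(u)$;
4. $G_{++}\approx0$ on $P_{ij}(u)$.

Take $a\in e_iR_{u+\alpha_i}e_i$ and $b\in e_jR_{u+\alpha_j}e_j$. View them in $R_v$ by adding a last strand of colour $j$ to $a$ and of colour $i$ to $b$. Then
$$\varepsilon(\psi_{n-1}a\psi_{n-1})=\varepsilon(a)e_j .$$
Indeed, on both sides only the terms $a_\pi\pi$ with $\pi\in\mathfrak S_{n-2}$ contribute. For these terms the two crossings produce $Q_{ji}(x_{n-1},x_n)$, which cancels the extra factor in the series $\omega_i(x_n)$ for $u+\alpha_j$.

Dots slide through a crossing of different colours, so the hypothesis gives
$$F\cdot(b\psi_{n-1}a)=\sum_{k,l} b\,x_{n-1}^l\,f_{kl}\,\psi_{n-1}\,x_{n-1}^k\,a\equiv0 .$$
Multiply on the right by $\psi_{n-1}$ and apply $\varepsilon$ twice. We obtain
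$$\sum_{k,l}\varepsilon(bx_{n-1}^l)\,f_{kl}\,\varepsilon(x_{n-1}^ka)\equiv0\qquad\text{in }R_u.$$

Now take $a=x_{n-1}^pe_i$ or $a=c\,\psi_{n-2}e_{ii}$ with $c\in R_u$, and take $b=x_{n-1}^qe_j$ or $b=\psi_{n-2}e_{jj}$. Evaluate by (3).

- With no crossing, we find that the coefficient of $x^{-p-1}y^{-q-1}$ in $G_{--}$ is $\equiv0$. This gives 1, by Proposition 4(a).
- With one crossing (and $c=1$), we find that the polynomials in 2 and 3, evaluated at $x_{n-2}$ and multiplied by $e_i$ and $e_j$ respectively, are $\equiv 0$. This gives 2 and 3, by Proposition 4(b).
- With two crossings, we find that $G_{++}\cdot(e_jce_i)\equiv0$ for all $c$, where $y$ acts on the left and $x$ on the right. This gives 4, by induction for the pair $(j,i)$.

**Case $i=j$.** Taking $a=e_i$ gives $F(x_n,x_n)e_i\equiv0$. So $F\approx0$ on the diagonal of $P_{ii}(v)$, by Proposition 4(b). If $v_i=1$, the diagonal is everything, so assume $v_i\geq2$.

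Put $u=v-\alpha_i$. Let $X=P_i(u)^+$ be the space of chains $U\subset U'\subset V$ in which both quotients have dimension $\alpha_i$. On $X$ put $x=c_1(V/U')$ and $y=c_1(U'/U)$.

The choices of a second module $U''$ strictly between $U$ and $V$ form a $\mathbb P^1$-bundle over $X$, which maps to $P_{ii}(v)$. This map identifies the $\mathbb A^1$-bundle $\{U''\ne U'\}$ with the complement of the diagonal, since there $U=U'\cap U''$. By [F, Propositions 1.8 and 1.9], $\mathrm{CH}_*(P_{ii}(v))$ is therefore spanned by cycles on the diagonal and images of cycles pulled back from $X$. The pushforward of $F$ along the $\mathbb P^1$-bundle is
$$F'(x,y)=\frac{F(x,x)-F(x,y)}{x-y}.$$
So it suffices to show that $F'\approx0$ on $X$.

The formula for $\psi$ gives
$$F\cdot\psi=F(x_n,x_n)\,\psi+F'(x_n,x_{n-1})\,s_{n-1}e_{ii}.$$
The element $s_{n-1}e_{ii}=e_{ii}-(x_n-x_{n-1})\psi$ lies in $R_v$ and has square $e_{ii}$. Hence $h=F'(x_n,x_{n-1})e_{ii}\equiv0$.

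View $F'$ in $S_u[x,y]$. By (3), for $k\geq0$ and $a\in e_iR_ue_i$,
$$\operatorname{Res}_x(x^kF'\omega_i)\big|_{y=x_{n-1}}\,e_i=\varepsilon(x_n^kh)\equiv0,\qquad[F'\omega_i]_+\cdot a=\varepsilon(\psi ah)\equiv0 .$$
By Proposition 4(b) and induction, $\operatorname{Res}_x(x^kF'\omega_i)\approx0$ on $P_i(u)$, and $[F'\omega_i]_+\approx0$ on $P_{ii}(u)=P_i(u)^-$. Lemma 2 now gives $F'\approx0$ on $X$. ∎

**Proposition 6.**

(a) *Every trace on $A_v$ has the form $a\mapsto t(fa)$ with $f\in S_v$.*

(b) *Let $v=u+\alpha_i$. Every linear form $\tau$ on $e_iA_ve_i$ that satisfies $\tau(ab)=\tau(ba)$ for $b\in A_u$ has the form $a\mapsto t(f(x_n)a)$ with $f\in S_u[x]$.*

*Proof.* We use induction on $n$, the case $n=0$ being trivial. We prove (b) first.

Call a series $G=g(x)+\sum_{k\ge0}g_kx^{-k-1}$, with $g\in S_u[x]$ and $g_k\in S_u$, a *symbol* of $\tau$ if
$$\tau(x_n^kb)=t(g_kb),\qquad\tau(b\psi b')=t\big(b\,g(x_{n-1})e_i\,b'\big)\qquad(b,b'\in A_u,\ k\geq0).$$
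A symbol exists by induction. The coefficient $g_k$ comes from (a), applied to the trace $b\mapsto\tau(x_n^kb)$ on $A_u$. The polynomial $g$ comes from (b), applied to the form $c\mapsto\tau(\psi c)$ on $e_iA_ue_i$. This form satisfies the hypothesis of (b) because $\psi$ commutes with $A_{u-\alpha_i}$. If $u_i=0$, take $g=0$.

Put $f=[G/\omega_i]_+$. By (3), $f\omega_i$ is a symbol of $t(f(x_n)\,\cdot\,)$. So $\tau'=\tau-t(f(x_n)\,\cdot\,)$ has the symbol
$$G-f\omega_i\in x^{-m-1}S_u[[x^{-1}]].$$
If $m\ge0$, then $\tau'$ kills $A_u\psi A_u$, and it kills $x_n^kA_u$ for $k<m$. If $m<0$, the polynomial part of this symbol has degree less than $-m$, so $\tau'$ kills each sum $\sum_p b_p\psi b_p'$ of the kind described in (A1). In both cases (A1) gives $\tau'=0$. This proves (b).

For (a), let $\tau$ be a trace on $A_v$. By (b), there are $f_i\in S_v[x]$ with $\tau=t(f_i(x_n)\,\cdot\,)$ on $e_iA_ve_i$. For $a\in e_iR_ve_j$ and $b\in e_jR_ve_i$,
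$$t\Big(\big(f_i(x_n)a-af_j(x_n)\big)b\Big)=\tau(ab)-\tau(ba)=0 .$$
By Proposition 5, $f_i(x)-f_j(y)\approx0$ on $P_{ij}(v)$ for all $i$ and $j$.

By Lemma 3, the functionals $\gamma\mapsto\int_\gamma f_i$ on the groups $\mathrm{CH}_*(P_i(v))$ all come from one functional on $\mathrm{CH}_*(L_v)$. By (G1) and (G2), that functional is integration of some $f\in S_v$. Thus $f-f_i\approx0$ on $P_i(v)$.

Proposition 4(b) now shows that $\tau=t(f\,\cdot\,)$ on every $e_iA_ve_i$. Both forms are traces, so both vanish on $e_iA_ve_j$ for $i\ne j$. Hence they are equal. ∎

**Proof of the Theorem.** By (A2) and Proposition 6(a), some form $t(f\,\cdot\,)$ is nondegenerate on $A_v$. Hence $t$ is nondegenerate, and $a\equiv0$ means exactly that $a=0$ in $A_v$. Proposition 4(a) and (G1) then give $\ker\kappa_a=\ker\kappa_g$.

If $z\in Z(A_v)$, then $t(z\,\cdot\,)$ is a trace, so it equals $t(f\,\cdot\,)$ for some $f\in S_v$. Nondegeneracy gives $z=\kappa_a(f)$. Thus $\kappa_a$ is onto, and (G2) yields the isomorphism. It remains only to identify it with Webster's map.

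## 7. Identification with Webster's map

Let $\Bbbk=\mathbb C$ and $G_v=\prod_i GL(v_i)$. We recall the definition in [W], which rests on [W2].

Let $\mathcal L$ be the $G_v$-equivariant D-module obtained by pushing forward the structure sheaves of the spaces of representations with a complete flag of type $\nu$, and summing over $\nu$. The algebra $R_v$ acts on $\mathcal L$ as in [VV]: the dot $x_a$ acts by the first Chern class of the $a$-th line bundle of the flag. Microlocalizing $\mathcal L$ and restricting to the stable locus gives a sheaf $C$ on $M_v$. The identification $A_v=\operatorname{Ext}^\bullet(C,C)$ is induced by this action. Webster's map $\phi_W$ sends $c\in H^*(M_v)=\operatorname{Ext}^\bullet(\mathbb C_{M_v},\mathbb C_{M_v})$ to its action on $C=\mathbb C_{M_v}\otimes C$.

Let $f\in S_v=H^*(BG_v)$. On the flag space of type $\nu$, the $x_a$ with $\nu_a=i$ are the Chern roots of $V_i$. By the projection formula, the symmetric polynomial $f$ in the dots acts on $\mathcal L$ as the characteristic class $f$. Microlocalization is a sheaf pullback followed by an extension of scalars. These operations, and restriction to an open set, commute with the action of classes pulled back from $BG_v$. Hence $\phi_W\kappa_g=\kappa_a$. (The opposite sign convention for the dots multiplies degree $2d$ by $(-1)^d$, which does not affect bijectivity.)

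Since $\kappa_g$ is onto, $\phi_W=\phi$. This completes the proof of the Theorem, which contains both assertions of [W, Theorem A]. ∎
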